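\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\acts}{\curvearrowright}
\newcommand{\diag}{\operatorname{diag}}

\title[Comparison for elementary amenable groups]{Dynamical comparison and non-free almost finite actions for elementary amenable groups}
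\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every action of an elementary amenable group on a compact Hausdorff space has dynamical comparison. No freeness, minimality, or condition on dimension or boundaries is required, and the same holds for all subexponentially amenable groups. It follows that a minimal action of such a group on an infinite compact metrizable space is almost finite if and only if it is essentially free and has the small boundary property, in which case the crossed product is $\CZ$-stable. This proves a conjecture of Li and Ma. We also construct a minimal topologically free action of an elementary amenable group on the Cantor set whose crossed product is not $\CZ$-stable.
\end{abstract}

\maketitle

\section{Introduction}

Let a countable amenable group $G$ act on an infinite compact metrizable space $X$. The crossed product $C(X)\rtimes_r G$ is simple exactly when the action is minimal and topologically free \cite{AS}. In that case the only hypothesis of the classification theorem for nuclear $C^*$-algebras that remains to be checked is $\CZ$-stability. The main dynamical tool for checking it is almost finiteness, which was introduced by Matui \cite{Matui} for ample groupoids and by Kerr \cite{Kerr} for actions on compact metrizable spaces. For free actions, Kerr and Szab\'o \cite{KS} showed that almost finiteness is the conjunction of the small boundary property and dynamical comparison.

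Without freeness there is a further obstruction: an almost finite action is essentially free, and Joseph \cite{J2} found minimal topologically free actions of amenable groups that are not. Li and Ma \cite[Theorem B]{LM} proved that minimal topologically free actions of virtually $\Z$ groups with the small boundary property are almost finite, and they made the following conjecture.

\begin{conj}[{\cite[Conjecture 1.2]{LM}}]\label{conj: LM}
If a minimal action of an elementary amenable group on an infinite compact metrizable space is essentially free and has the small boundary property, then it is almost finite, and its crossed product is $\CZ$-stable.
\end{conj}

Gardella, Geffen, Gesing, Kopsacheilis and Naryshkin \cite{GGGKN} extended the Kerr--Szab\'o theorem to essentially free actions. This reduces Conjecture \ref{conj: LM} to dynamical comparison. It also settles the conjecture for groups of polynomial growth, whose minimal actions have comparison by a theorem of Naryshkin \cite{N1}.

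Comparison is now well understood on zero-dimensional spaces. After the work of Downarowicz and Zhang \cite{DZ} on groups of subexponential growth, of Kerr and Naryshkin \cite{KN} on elementary amenable groups, and of Naryshkin \cite{N2} on extensions, Glasner and Liu \cite{GL} proved it for all actions of amenable groups on such spaces. See \cite{ET, LMW} for ample groupoids. They deduced that free actions with the \emph{topological} small boundary property, such as free actions on finite-dimensional spaces, are almost finite. The small boundary property itself does not allow this reduction to dimension zero. It provides boundaries which are null for all invariant measures, but gives no way of moving them into a small open set. Apart from \cite{N1}, the main results on general spaces are those of \cite{N3}, which cover free minimal actions of FC groups, and free actions of a larger class of groups under a covering hypothesis. Whether comparison is automatic is asked in \cite[Problem XXXIII]{STW} and \cite[Question 6.2.3]{Ga}. It can fail for minimal actions of non-amenable groups \cite{BP}, and for minimal amenable groupoids with infinite-dimensional unit space \cite{KM}.

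Our first theorem gives comparison with no hypothesis on the action or the space. It applies to the \emph{subexponentially amenable} groups (Definition \ref{defn: SG}), which include all elementary amenable groups and all groups of subexponential growth.

\begin{mainthm}[Corollary \ref{cor: comparison}]\label{thm: A}
Every action of a subexponentially amenable group on a compact Hausdorff space has dynamical comparison.
\end{mainthm}

As far as we know, this is new already for free minimal actions with the small boundary property of the lamplighter group $\Z_2\wr\Z$ or of the Grigorchuk group. Together with \cite{GGGKN}, it determines which minimal actions of these groups are almost finite.

\begin{mainthm}[Corollary \ref{cor: af}]\label{thm: B}
A minimal action of a subexponentially amenable group on an infinite compact metrizable space is almost finite if and only if it is essentially free and has the small boundary property.
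\end{mainthm}

The consequence for crossed products is as follows. With Theorem \ref{thm: B}, it proves Conjecture \ref{conj: LM}.

\begin{mainthm}[Corollary \ref{cor: Cstar}]\label{thm: C}
Let $G\acts X$ be a minimal action of a subexponentially amenable group on an infinite compact metrizable space, and assume that it has the small boundary property. Suppose that either
\begin{enumerate}[label=(\roman*)]
\item the action is essentially free, or
\item the action is topologically free and $G$ has only countably many subgroups, as when $G$ is virtually polycyclic.
\end{enumerate}
Then the action is almost finite, and $C(X)\rtimes_r G$ is $\CZ$-stable and classifiable by its Elliott invariant.
\end{mainthm}

Essential freeness is necessary for almost finiteness but not for $\CZ$-stability: the crossed products of Joseph's actions are $\CZ$-stable \cite{GGGKN}. One might therefore expect topological freeness to suffice for the $C^*$-algebraic conclusion of Theorem \ref{thm: C}. It does not, even on the Cantor set.

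\begin{mainthm}[Theorem \ref{thm: example}]\label{thm: D}
There is a minimal, uniquely ergodic, topologically free action of a countable locally virtually abelian group $G$ on the Cantor set $X$ such that $C(X)\rtimes_r G$ is not $\CZ$-stable.
\end{mainthm}

The obstruction is Villadsen's Chern class argument \cite{Vi}, with the tori supplied by the isotropy groups instead of the space.

We derive Theorem \ref{thm: A} from a topological form of Hall's marriage theorem, which is better suited to induction on the group. It says that if a closed set can be spread \emph{fractionally} over an open set with room to spare, then it is subequivalent to that set (Theorem \ref{thm: main}). We never construct towers or markers. All matching is done by greedy moves which subtract an open set from a closed set and a closed set from an open set, a device that goes back to \cite{N1}. We organize these moves into levels of priority, in the spirit of the auction algorithm \cite{Be}, so that the unmatched part decays exponentially with the number of levels. In the measurable and zero-dimensional settings such decay comes from augmenting paths \cite{LN, CJKMST, DZ}, and \cite{GL} also proceeds by making the unmatched part small in the type semigroup. Here augmenting paths are not available, and the levels are found by a monotone iteration instead (Proposition \ref{prop: weighted}). Exponential decay then outweighs the growth of a subexponential quotient, and the problem passes to the kernel. A second monotonicity argument (Lemma \ref{lem: reserve}) ensures that this step uses no additional copy of the open set, so that it can be repeated through any number of extensions.

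We have not been able to treat all amenable groups. Our reductions are valid for every group, and the hypothesis on the group enters only through the convergence of one series in Theorem \ref{thm: extension}. In view of Theorem \ref{thm: A} and \cite{GL}, we record the remaining statement as a conjecture.

\begin{conj}
Every action of a countable amenable group on a compact Hausdorff space has dynamical comparison.
\end{conj}

\section{Preliminaries}\label{sec: prelim}

Throughout, $G$ is a countable discrete group acting by homeomorphisms on a non-empty compact Hausdorff space $X$. We write $M_G(X)$ for the set of invariant Radon probability measures. For a function $f$ on $X$ we put $(gf)(x)=f(g^{-1}x)$ and $f_+=\max(f,0)$. The action is \emph{topologically free} if the fixed point set of every $g\neq e$ has empty interior, and \emph{essentially free} if these sets are null for every $\mu\in M_G(X)$. It has the \emph{small boundary property} if $X$ has a basis of open sets whose boundaries are null for every $\mu\in M_G(X)$.

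\begin{defn}\label{defn: SG}
The \emph{subexponentially amenable} groups form the smallest class of countable groups which contains the finitely generated groups of subexponential growth and is closed under extensions and directed unions.
\end{defn}

These groups are amenable. Chou \cite[Proposition 2.2]{Ch} showed that the elementary amenable groups are generated from the finite and the abelian groups by extensions and directed unions alone. Hence every countable elementary amenable group is subexponentially amenable. See \cite{Os} for classes of this kind in general.

\begin{defn}[\cite{Kerr}]\label{defn: comparison}
For a closed set $A$ and an open set $O$, write $A\prec O$ if $A$ is covered by finitely many open sets $V_i$ which have pairwise disjoint translates $g_iV_i\subset O$. The action has \emph{dynamical comparison} if the following holds: whenever $U$ and $O$ are open sets with $\mu(U)<\mu(O)$ for all $\mu\in M_G(X)$, one has $A\prec O$ for every closed $A\subset U$.
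\end{defn}

An \emph{open castle} is a finite family of pairs $(S_i,V_i)$, with $S_i\subset G$ finite and $V_i\subset X$ open, whose levels $sV_i$, $s\in S_i$, are pairwise disjoint.

\begin{defn}[\cite{Kerr, KS}]
Let $G$ be amenable and $X$ metrizable. The action is \emph{almost finite} if for every finite $K\subset G$ and $\eps>0$ there is an open castle such that
\begin{enumerate}[label=(\roman*)]
\item $|KS_i\setminus S_i|<\eps|S_i|$ for all $i$, and all levels have diameter less than $\eps$;
\item $X\setminus\bigsqcup_i S_iV_i\prec\bigsqcup_i S_i'V_i$ for some $S_i'\subset S_i$ with $|S_i'|<\eps|S_i|$.
\end{enumerate}
It is \emph{almost finite in measure} if the same holds with (ii) replaced by the condition $\sup_{\mu\in M_G(X)}\mu(X\setminus\bigsqcup_iS_iV_i)<\eps$.
\end{defn}

The following known results are used only for Theorems \ref{thm: B} and \ref{thm: C}.

\begin{thm}\label{thm: known}
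Let $G\acts X$ be a minimal action of an amenable group on an infinite compact metrizable space.
\begin{enumerate}[label=(\roman*)]
\item The action is almost finite if and only if it is almost finite in measure and has dynamical comparison \cite[Propositions 2.8 and 2.9]{LM}.
\item If it is almost finite in measure, then it is essentially free \cite[Proposition 3.6]{LM}.
\item If it is essentially free, then it is almost finite in measure if and only if it has the small boundary property \cite{GGGKN}.
\item If it is almost finite, then $C(X)\rtimes_r G$ is $\CZ$-stable. This is \cite[Theorem 12.4]{Kerr}; for the removal of freeness see \cite[Remark 2.14]{LM} and \cite{MW}.
\item If it is topologically free and $G$ has only countably many subgroups, then it is essentially free \cite[Corollary 2.4]{J1}.
\end{enumerate}
\end{thm}

We need to count sets with multiplicity, much as in Ma's generalized type semigroup \cite{Ma}. Let $\CU$ and $\CL$ be the sets of bounded functions $X\to\{0,1,2,\dots\}$ which are upper and lower semicontinuous, respectively. We think of elements of $\CU$ as \emph{demands} and of elements of $\CL$ as \emph{supplies}. Both sets are closed under sums, minima and translations. Moreover,
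\begin{equation}\label{eq: semi}
a\in\CU,\ b\in\CL\quad\Longrightarrow\quad (a-b)_+\in\CU,\ (b-a)_+\in\CL.
\end{equation}

\begin{defn}
For $a\in\CU$ and $b\in\CL$, write $a\prec b$ if there are open sets $V_1,\dots,V_n$ and $g_1,\dots,g_n\in G$ with
\[a\le\sum_i1_{V_i}\qquad\text{and}\qquad\sum_i1_{g_iV_i}\le b.\]
We say that $(a,b)$ \emph{reduces to} $(a',b')\in\CU\times\CL$ if $a'\prec b'$ implies $a\prec b$.
\end{defn}

For indicator functions this is the relation of Definition \ref{defn: comparison}. It is preserved when $a$ is decreased or $b$ is increased. If $ga\le b$ for some $g\in G$, then $a\prec b$, as one sees by taking $V_i=g^{-1}\{b\ge i\}$.

Next we introduce a fractional version of this relation, in which no continuity is required. A \emph{weight} is a function $\omega:G\to[1,\infty)$ with $\omega(e)=1$ and $\omega(gh)\le\omega(g)\omega(h)$.

\begin{defn}
Let $f,h\geq 0$ be bounded Borel functions on $X$, and let $\omega$ be a weight. Write $f\preceq_\omega h$ if there are a finite set $F\subset G$ and bounded Borel functions $\varphi_g\ge0$, $g\in F$, with
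\[f\le\sum_{g\in F}\varphi_g\qquad\text{and}\qquad\sum_{g\in F}\omega(g)\,g\varphi_g\le h.\]
We call $(\varphi_g)$ a \emph{plan supported on $F$}. For $\omega\equiv1$ we write $f\preceq h$.

The action has \emph{fractional comparison} if $a\prec b$ whenever $a\in\CU$, $b\in\CL$ and $a\preceq\lambda b$ for some $0<\lambda<1$.
\end{defn}

After scaling a plan pointwise, we may always assume that $\sum_g\varphi_g=f$. Relations $f\preceq_\omega h$ can be added and multiplied by non-negative constants, and $f\le h$ implies $f\preceq_\omega h$. The relation is also transitive. Indeed, let $(\varphi_g)$ be a plan for $f\preceq_\omega h$, and let $(\psi_s)$ be a plan for $h\preceq_\omega k$ with $\sum_s\psi_s=h$. Put $\theta_{s,g}=\varphi_g\cdot g^{-1}(\psi_s/h)$, where $0/0=0$. Then $\sum_s\theta_{s,g}=\varphi_g$, and
\[\sum_{s,g}\omega(sg)\,sg\,\theta_{s,g}\le\sum_s\omega(s)\,s\Big(\frac{\psi_s}{h}\sum_g\omega(g)\,g\varphi_g\Big)\le\sum_s\omega(s)\,s\psi_s\le k.\]
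We use these rules without comment. Between demands and supplies, Borel plans can be made continuous.

\begin{lem}\label{lem: continuous}
Let $a\in\CU$, $b_1,\dots,b_n\in\CL$ and $\lambda_1,\dots,\lambda_n>0$, and suppose that $a\preceq_\omega\sum_i\lambda_ib_i$. Then there are a finite set $F\subset G$ and continuous functions $\varphi_{i,g}\ge0$, for $1\le i\le n$ and $g\in F$, such that
\[a\le\sum_{i,g}\varphi_{i,g}\qquad\text{and}\qquad\sum_g\omega(g)\,g\varphi_{i,g}\le2\lambda_ib_i\quad\text{for each }i.\]
\end{lem}

\begin{proof}
Put $h=\sum_i\lambda_ib_i$, and let $(\psi_g)_{g\in F}$ be a plan for $a\preceq_\omega h$. For a family $\varphi=(\varphi_{i,g})$ define a function $\Phi_\varphi$ on $Y=X\times\{0,\dots,n\}$ by
\[\Phi_\varphi(\cdot,0)=\sum_{i,g}\varphi_{i,g}-a,\qquad\Phi_\varphi(\cdot,i)=\lambda_ib_i-\sum_g\omega(g)\,g\varphi_{i,g}\quad(i\ge1).\]
The Borel family $\varphi^0_{i,g}=\psi_g\cdot g^{-1}(\lambda_ib_i/h)$ satisfies $\Phi_{\varphi^0}\ge0$, and $\varphi^0_{i,g}$ vanishes outside the open set $O_{i,g}=g^{-1}\{b_i>0\}$.

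Let $\mathcal K$ be the convex set of families $\varphi$ with $0\le\varphi_{i,g}\in C_c(O_{i,g})$. The non-negative functions in $C_c(O_{i,g})$ approximate $\varphi^0_{i,g}$ in $L^1$ of any finite Radon measure. Hence $\sup_{\varphi\in\mathcal K}\int\Phi_\varphi\,d\nu\ge0$ for every Radon probability measure $\nu$ on $Y$. For $\varphi\in\mathcal K$ the function $\Phi_\varphi$ is lower semicontinuous, so $\int\Phi_\varphi\,d\nu$ is weak$^*$ lower semicontinuous in $\nu$. It is also affine in each variable. By the minimax theorem \cite{Fan}, for every $\eps\in(0,1)$ there is $\varphi\in\mathcal K$ with $\Phi_\varphi\ge-\eps$ on $Y$.

Since $a$ and $b_i$ are integer-valued and $g\varphi_{i,g}$ vanishes where $b_i$ does, it follows that $\sum_{i,g}\varphi_{i,g}\ge(1-\eps)a$ and $\sum_g\omega(g)\,g\varphi_{i,g}\le(\lambda_i+\eps)b_i$. For small $\eps$, the family $\varphi/(1-\eps)$ is as required.
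\end{proof}

\begin{cor}\label{cor: split}
Let $a\in\CU$, $b_1,b_2\in\CL$ and $\lambda_1,\lambda_2>0$.
\begin{enumerate}[label=(\roman*)]
\item If $a\preceq_\omega\lambda_1b_1$, then there are $r\in\CL$ and $q\in\CU$ with $a\le r\le q\preceq_\omega4\lambda_1b_1$.
\item If $a\preceq_\omega\lambda_1b_1+\lambda_2b_2$, then there are $a^1,a^2\in\CU$ with $a^i\le a\le a^1+a^2$ and $a^i\preceq_\omega4\lambda_ib_i$ for $i=1,2$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Lemma \ref{lem: continuous} and put $h_i=\sum_g\varphi_{i,g}$. These functions are continuous and satisfy $2h_i\preceq_\omega4\lambda_ib_i$. For (i), let $r(x)$ and $q(x)$ be the number of integers $k\ge1$ with $k<2h_1(x)$ and with $k\le2h_1(x)$, respectively. For (ii), take $a^1=a1_{\{h_1\ge h_2\}}$ and $a^2=a1_{\{h_2\ge h_1\}}$, so that $a^i\le2h_i$.
\end{proof}

\section{Comparison and almost finiteness}\label{sec: main}

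This section contains the proofs of Theorems \ref{thm: A}, \ref{thm: B} and \ref{thm: C}. The group $G$ is arbitrary until Theorem \ref{thm: extension}. We start with the compactness argument that turns pointwise matchings into open ones.

\begin{lem}\label{lem: absorb}
Let $a,a'\in\CU$, $b,b'\in\CL$ and $g\in G$ satisfy $0\le g(a-a')\le b-b'$. Then $(a,b)$ reduces to $(a',b')$.
\end{lem}

\begin{proof}
Let $V_i$ and $g_i$ witness $a'\prec b'$. Consider all tuples of open sets $W_i$ with $\overline{W_i}\subset V_i$. The closed sets $\{a'>\sum_i1_{W_i}\}$ form a downward directed family with empty intersection, so one of them is empty. Fix such a tuple, and put
\[p=\sum_i1_{W_i}\in\CL,\qquad q=\sum_i1_{g_i\overline{W_i}}\in\CU.\]
Then $a'\le p$ and $q\le b'$. By \eqref{eq: semi} we have $(a-p)_+\in\CU$ and $b-q\in\CL$, and
\[g(a-p)_+\le g(a-a')\le b-b'\le b-q.\]
Therefore $(a-p)_+\prec b-q$. Adding the sets $W_i$ and the elements $g_i$ to a witness of this relation gives $a\prec b$.
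\end{proof}

Given $(a,b)\in\CU\times\CL$ and $g\in G$, put $m=\min(a,g^{-1}b)$. The \emph{$g$-move} replaces $(a,b)$ by
\begin{equation}\label{eq: move}
(a-m,\ b-gm)=\big((a-g^{-1}b)_+,\ (b-ga)_+\big).
\end{equation}
The new pair lies in $\CU\times\CL$ by \eqref{eq: semi}. At every point $x$, either the new demand vanishes at $x$ or the new supply vanishes at $gx$. This remains true after any further moves, because moves only decrease both functions.

\begin{lem}\label{lem: translate}
Let $a_1,\dots,a_k\in\CU$, $b\in\CL$ and $g_1,\dots,g_k\in G$. If $\sum_jg_ja_j\prec b$, then $\sum_ja_j\prec b$.
\end{lem}

\begin{proof}
Choose open sets $V_i$ and elements $s_i\in G$ with $\sum_jg_ja_j\le\sum_i1_{V_i}$ and $\sum_ib_i\le b$, where $b_i=1_{s_iV_i}$. For each pair $(i,j)$ in turn, apply the $s_ig_j$-move to the current values of $a_j$ and $b_i$. This subtracts the same function from $g_ja_j$ and from $s_i^{-1}b_i$, so the inequality $\sum_jg_ja_j\le\sum_is_i^{-1}b_i$ persists. At the end $\min(g_ja_j,s_i^{-1}b_i)=0$ for all $i$ and $j$, so all the demands have become zero. Now undo the moves one at a time, applying Lemma \ref{lem: absorb} to the total demand and the total supply. This gives $\sum_ja_j\prec\sum_ib_i\le b$ for the original functions.
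\end{proof}

Fix a finite set $F\subset G$ together with an enumeration. To \emph{sweep} a pair is to apply the $g$-moves, $g\in F$, one after another. Given demands $a_0,\dots,a_{T-1}\in\CU$ and a supply $b\in\CL$, their \emph{run} is defined as follows. Put $b_T=b$. For $j=T-1,\dots,0$, in this order, let $(a_j',b_j)$ be the result of sweeping $(a_j,b_{j+1})$. Thus demands with higher index are served first. We call $a_j'$ the \emph{remaining demands} and $b_0$ the \emph{final supply}.

\begin{lem}\label{lem: run}
A run has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If the demands $a_j$ are replaced by smaller ones, then the remaining demands do not increase and the final supply does not decrease.
\item Let $c\in\CU$ and $p_0,\dots,p_{T-1}\in\CL$. If $c+\sum_j(a_j'-p_j)_+\prec b_0$, then $c+\sum_j(a_j-p_j)_+\prec b$.
\item Suppose that $a_j\le a$ for all $j$, where $a\preceq\lambda b$ by a plan supported on $F$. Let $\omega$ be a weight with $\omega\le\kappa$ on $F\cup F^{-1}$. Then for every $j$,
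\[b-b_j\preceq_\omega\kappa\sum_{i\ge j}(a_i-a_i')\qquad\text{and}\qquad a_j'\preceq_\omega\kappa\lambda(b-b_j).\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) In \eqref{eq: move}, the new demand is increasing in $a$ and decreasing in $b$, and the new supply is decreasing in $a$ and increasing in $b$. The claim follows by induction on the number of moves.

(ii) Undo the moves one at a time. Undoing a $g$-move adds some function $m$ to one of the demands and adds $gm$ to the supply. The left-hand side of the relation then increases by a function between $0$ and $m$, so Lemma \ref{lem: absorb} applies.

(iii) Let $m_{i,g}$ be the function subtracted from the $i$th demand in its $g$-move. Then $a_i-a_i'=\sum_gm_{i,g}$ and $b-b_j=\sum_{i\ge j}\sum_ggm_{i,g}$. Moving $gm_{i,g}$ by $g^{-1}$ gives the first relation.

For the second, let $(\varphi_g)_{g\in F}$ be a plan for $a\preceq\lambda b$ with $\sum_g\varphi_g=a$, and put $\psi_g=\varphi_ga_j'/a$. If $a_j'(x)>0$, then $b_j(gx)=0$ for all $g\in F$. Hence $\sum_gg\psi_g\le\lambda b1_{\{b_j=0\}}\le\lambda(b-b_j)$, while $\sum_g\psi_g=a_j'$.
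\end{proof}

A run may use up all of the supply in a large region, leaving nothing for the demands that remain there. The next lemma will show that this happens only where the demand was already very small compared with the original supply. We will set that part of the demand aside and repeat the run without it.

\begin{lem}\label{lem: reserve}
Let $a\in\CU$ and $b,b^*\in\CL$ with $b^*\le b$. Suppose that $a\preceq_\omega b$ and $b-b^*\preceq_\omega\theta b$, where $0<\theta<1$. Then for every $\delta>0$ there are $a^1,a^2\in\CU$ with
\[a^1\le a\le a^1+a^2,\qquad a^1\preceq_\omega\frac{4}{1-\theta}\,b^*,\qquad a^2\preceq_\omega\delta b.\]
\end{lem}

\begin{proof}
Iterating $b\preceq_\omega b^*+\theta b$ gives $a\preceq_\omega b\preceq_\omega(1-\theta)^{-1}b^*+\theta^nb$ for every $n$. Choose $n$ with $4\theta^n\le\delta$ and apply Corollary \ref{cor: split}(ii).
\end{proof}

Our first reduction turns any amount of slack into an arbitrarily large amount.

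\begin{prop}\label{prop: square}
Let $a\in\CU$ and $b\in\CL$ satisfy $a\preceq\lambda b$, where $0<\lambda<1$. For every $\eps>0$, the pair $(a,b)$ reduces to a pair $(a^\sharp,b^\sharp)$ with $a^\sharp\preceq\eps b^\sharp$.
\end{prop}

\begin{proof}
By iteration, it is enough to prove this for $\eps=\lambda^{3/2}$. Let $F$ support a plan for $a\preceq\lambda b$. We use Lemma \ref{lem: run} with $T=1$, $\omega\equiv1$ and $\kappa=1$.

Let $b^*$ be the supply left after sweeping $(a,b)$. Then $b-b^*\preceq a\preceq\lambda b$. Put $C=4/(1-\lambda)$. For any $\delta>0$, Lemma \ref{lem: reserve} gives $a^1\le a\le a^1+a^2$ with $a^1\preceq Cb^*$ and $a^2\preceq\delta b$. Let $(a',b^\sharp)$ be the result of sweeping $(a^1,b)$, and put $a^\sharp=a'+a^2$. By Lemma \ref{lem: run}(ii), with $c=a^2$ and $p_0=0$, the pair $(a,b)$ reduces to $(a^\sharp,b^\sharp)$.

Put $m=a^1-a'$. Parts (i) and (iii) of Lemma \ref{lem: run} give $b^*\le b^\sharp$ and
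\[m\preceq Cb^\sharp,\qquad b\preceq b^\sharp+m,\qquad a'\preceq\lambda m.\]
In particular, $a^2\preceq\delta(1+C)b^\sharp$. Now put $y=a'+(1-\lambda)m$. Then
\[y+\lambda m=a^1\preceq\lambda b\preceq\lambda b^\sharp+\lambda m.\]
Applying this $N$ times yields $Ny+\lambda m\preceq N\lambda b^\sharp+\lambda m$, and so $y\preceq(\lambda+C/N)b^\sharp$. On the other hand, $a'=\lambda a'+(1-\lambda)a'\preceq\lambda a'+(1-\lambda)\lambda m=\lambda y$. Altogether,
\[a^\sharp\preceq\big(\lambda^2+C/N+\delta(1+C)\big)b^\sharp.\]
The constant is less than $\lambda^{3/2}$ when $\delta$ is small and $N$ is large.
\end{proof}

Proposition \ref{prop: square} gives no useful control on the support of the new plan. The next proposition, which is the main step of the paper, gives the same conclusion for weights that may grow exponentially.

\begin{prop}\label{prop: weighted}
Let $a\in\CU$ and $b\in\CL$ satisfy $a\preceq2^{-7}b$ by a plan supported on $F$. Let $\omega$ be a weight with $\omega\le2$ on $F\cup F^{-1}$. For every $\eps>0$, the pair $(a,b)$ reduces to a pair $(a^\sharp,b^\sharp)$ with $a^\sharp\preceq_\omega\eps b^\sharp$.
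\end{prop}

\begin{proof}
Fix $T\ge1$ with $(1+16T)2^{-T}\le\eps$. All runs below use the set $F$ and start from the supply $b$. We have $a\preceq_\omega2^{-6}b$. Also, by Lemma \ref{lem: run}(iii), any run with demands $a_0,\dots,a_{T-1}\le a$ satisfies
\begin{equation}\label{eq: run}
b-b_0\preceq_\omega2\sum_{i=0}^{T-1}a_i\qquad\text{and}\qquad a_j'\preceq_\omega2^{-5}\sum_{i=j}^{T-1}a_i.
\end{equation}

Call functions $a_0,\dots,a_T\in\CU$ and $p_1,\dots,p_T\in\CL$ an \emph{admissible system} if $a_0=a$, all $a_j\le a$, and the run of $a_0,\dots,a_{T-1}$ satisfies
\begin{equation}\label{eq: admissible}
a_{j-1}'\le p_j\quad\text{and}\quad\min(p_j,a)\le a_j\qquad(1\le j\le T).
\end{equation}
In words, a neighbourhood of whatever remains unserved at level $j-1$ is submitted again at level $j$, where it has higher priority.

\smallskip
\emph{Step 1. For each $s=0,\dots,T$ there is an admissible system with}
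\begin{equation}\label{eq: decay}
a_j\preceq_\omega2^{T-s-j-3}\,b\qquad(0\le j\le T).
\end{equation}
For $s=0$, take $a_j=a$ and let each $p_j$ be the constant $\max a$. Suppose we have such a system for some $s<T$. By \eqref{eq: run} and \eqref{eq: decay}, for $1\le j\le T$,
\[a_{j-1}'\preceq_\omega2^{-5}\sum_{i\ge j-1}2^{T-s-i-3}\,b=2^{T-s-j-6}\,b.\]
Corollary \ref{cor: split}(i) gives $r_j\in\CL$ and $q_j\in\CU$ with
\[a_{j-1}'\le r_j\le q_j\preceq_\omega2^{T-(s+1)-j-3}\,b.\]
Put $\hat a_0=a$, and for $j\ge1$ put $\hat a_j=\min(a_j,q_j)$ and $\hat p_j=\min(p_j,r_j)$. Since $\hat a_j\le a_j$ for all $j$, Lemma \ref{lem: run}(i) shows that the new run satisfies $\hat a_{j-1}'\le a_{j-1}'\le\hat p_j$. Also $\min(\hat p_j,a)\le\min(a_j,r_j)\le\hat a_j$. So the new system is admissible. It satisfies \eqref{eq: decay} for $s+1$: this holds for $j\ge1$ by the choice of $q_j$, and for $j=0$ because $s+1\le T$.

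\smallskip
\emph{Step 2. The pair $(a^\sharp,b^\sharp)$.} Fix the system obtained for $s=T$, so that $a_j\preceq_\omega2^{-j-3}b$. Let $b^*$ be the final supply of its run. By \eqref{eq: run} we have $b-b^*\preceq_\omega\frac12b$. Lemma \ref{lem: reserve} gives $a^1,a^2\in\CU$ with
\[a^1\le a\le a^1+a^2,\qquad a^1\preceq_\omega8b^*,\qquad a^2\preceq_\omega2^{-T-1}b.\]
Put $c_j=\min(a_j,a^1)$ for $0\le j\le T$. Let $c_j'$ be the remaining demands and $b^\sharp$ the final supply of the run of $c_0,\dots,c_{T-1}$. By Lemma \ref{lem: run}(i), we have $b^*\le b^\sharp$ and $c_j'\le a_j'\le p_{j+1}$. By \eqref{eq: run}, we have $b-b^\sharp\preceq_\omega2Ta^1\preceq_\omega16Tb^\sharp$. Hence $a^\sharp=a_T+a^2$ satisfies
\[a^\sharp\preceq_\omega2^{-T}b\preceq_\omega2^{-T}(1+16T)\,b^\sharp\le\eps b^\sharp.\]

\smallskip
\emph{Step 3. The pair $(a,b)$ reduces to $(a^\sharp,b^\sharp)$.} Suppose that $a^\sharp\prec b^\sharp$. Since $(c_j'-p_{j+1})_+=0$ for all $j<T$, Lemma \ref{lem: run}(ii) gives
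\begin{equation}\label{eq: served}
a^2+a_T+\sum_{j=0}^{T-1}(c_j-p_{j+1})_+\prec b.
\end{equation}
By \eqref{eq: admissible} we have $\min(c_j,p_{j+1})\le\min(a^1,a_{j+1})=c_{j+1}$, and therefore $c_j\le(c_j-p_{j+1})_++c_{j+1}$. Chaining these inequalities, and using $c_0=a^1$ and $c_T\le a_T$, we find that the left-hand side of \eqref{eq: served} is at least $a^2+a^1\ge a$. Thus $a\prec b$.
\end{proof}

We can now pass from a subgroup to the whole group.

\begin{thm}\label{thm: extension}
Let $H$ be a subgroup of $G$. Suppose that for every finite set $S\subset G$, the number of cosets $Hg$ with $g\in S^n$ grows subexponentially in $n$. If the restricted action $H\acts X$ has fractional comparison, then so does $G\acts X$.
\end{thm}

\begin{proof}
Let $a\preceq\lambda b$ with $a\in\CU$, $b\in\CL$ and $0<\lambda<1$. We must show that $a\prec b$. By Proposition \ref{prop: square} we may assume that $a\preceq2^{-7}b$, by a plan supported on a finite symmetric set $F\ni e$. Let $\Gamma$ be the subgroup generated by $F$, let $|g|$ denote word length with respect to $F$, and put $\omega(g)=2^{|g|}$ for $g\in\Gamma$. Let $\CQ=\{Hg:g\in\Gamma\}$, and for $\xi\in\CQ$ choose $g_\xi\in\xi\cap\Gamma$ of minimal length. The growth hypothesis gives
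\begin{equation}\label{eq: series}
C=\sum_{\xi\in\CQ}\omega(g_\xi)^{-1}<\infty.
\end{equation}

Apply Proposition \ref{prop: weighted} to the action of $\Gamma$. This allows us to replace $(a,b)$ by a pair with $a\preceq_\omega(4C)^{-1}b$, and we may assume that $a\ne0$. By Lemma \ref{lem: continuous} there are continuous functions $\varphi_g\ge0$, $g\in\Gamma$, all but finitely many of them zero, such that
\[a\le h:=\sum_g\varphi_g\qquad\text{and}\qquad\sum_g\omega(g)\,g\varphi_g\le(2C)^{-1}b.\]
Put $h_\xi=\sum_{g\in\xi\cap\Gamma}\varphi_g$, and let $P$ be the finite non-empty set of $\xi\in\CQ$ with $h_\xi\ne0$. The closed sets
\[D_\xi=\{x\in X: h(x)\le C\omega(g_\xi)h_\xi(x)\},\qquad\xi\in P,\]
cover $X$, since at a point outside all of them \eqref{eq: series} would give $h=\sum_{\xi\in P}h_\xi<h$. Put $a_\xi=a1_{D_\xi}\in\CU$. Then $a\le\sum_{\xi\in P}a_\xi$, and by the minimality of $g_\xi$,
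\[g_\xi a_\xi\le\sum_{g\in\xi\cap\Gamma}C\omega(g)\,g_\xi\varphi_g.\]
Move the summand indexed by $g$ by the element $gg_\xi^{-1}$, which lies in $H$. The sum of all the moved functions, over all $\xi\in P$, is $C\sum_g\omega(g)\,g\varphi_g\le b/2$. Thus $\sum_{\xi\in P}g_\xi a_\xi\preceq b/2$ by a plan supported on a subset of $H$. Fractional comparison for $H$ gives $\sum_{\xi\in P}g_\xi a_\xi\prec b$, and Lemma \ref{lem: translate} gives $a\prec b$.
\end{proof}

\begin{thm}\label{thm: main}
Every action of a subexponentially amenable group on a compact Hausdorff space has fractional comparison.
\end{thm}

\begin{proof}
Call a countable group $Q$ \emph{good} if, for every action $G\acts X$ and every surjective homomorphism $\pi:G\to Q$, fractional comparison for $\ker\pi\acts X$ implies fractional comparison for $G\acts X$. Finitely generated groups of subexponential growth are good by Theorem \ref{thm: extension}.

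If $N$ is a normal subgroup of $Q$ and both $N$ and $Q/N$ are good, then $Q$ is good: pass from $\ker\pi$ to $\pi^{-1}(N)$, and then to $G$. If $Q$ is a directed union of good subgroups $Q_i$, then $Q$ is good, because every plan is supported in one of the groups $\pi^{-1}(Q_i)$. Hence all subexponentially amenable groups are good.

Now take $Q=G$ and let $\pi$ be the identity. The trivial group has fractional comparison, since for it $a\preceq\lambda b$ implies $a\le b$. The theorem follows.
\end{proof}

In particular, for these actions $(n+1)a\prec nb$ implies $a\prec b$, for all $a\in\CU$, $b\in\CL$ and $n\ge1$. This almost unperforation holds without minimality.

\begin{cor}\label{cor: comparison}
Every action of a subexponentially amenable group on a compact Hausdorff space has dynamical comparison.
\end{cor}

\begin{proof}
Let $A$ be closed and $O$ open, with $\mu(A)<\mu(O)$ for all $\mu\in M_G(X)$. The function $f=1_O-1_A$ is lower semicontinuous, so $\int f\,d\mu$ attains a minimum $2\eta>0$ on $M_G(X)$. We claim that some finite non-empty $F\subset G$ satisfies $|F|^{-1}\sum_{g\in F}f(gx)\ge\eta$ for all $x\in X$. Otherwise, take a F{\o}lner sequence $(F_n)$ and points $x_n$ at which this inequality fails for $F_n$. A weak$^*$ cluster point $\mu$ of the measures $|F_n|^{-1}\sum_{g\in F_n}\delta_{gx_n}$ is then invariant and has $\int f\,d\mu\le\eta$, a contradiction.

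For such a set $F$, using that the average of $1_O$ is at most $1$, we get
\[1_A\preceq\frac1{|F|}\sum_{g\in F}g^{-1}1_A\le\frac{1-\eta}{|F|}\sum_{g\in F}g^{-1}1_O\preceq(1-\eta)1_O.\]
Theorem \ref{thm: main} gives $A\prec O$.
\end{proof}

\begin{cor}\label{cor: af}
A minimal action of a subexponentially amenable group on an infinite compact metrizable space is almost finite if and only if it is essentially free and has the small boundary property.
\end{cor}

\begin{proof}
By Corollary \ref{cor: comparison} and Theorem \ref{thm: known}(i), the action is almost finite if and only if it is almost finite in measure. Now apply parts (ii) and (iii) of Theorem \ref{thm: known}.
\end{proof}

\begin{cor}\label{cor: Cstar}
Let $G\acts X$ be a minimal action of a subexponentially amenable group on an infinite compact metrizable space, with the small boundary property. Suppose that the action is essentially free, or that it is topologically free and $G$ has only countably many subgroups. Then it is almost finite, and $C(X)\rtimes_rG$ is $\CZ$-stable and classifiable by its Elliott invariant.
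\end{cor}

\begin{proof}
By Theorem \ref{thm: known}(v) the action is essentially free in both cases. It is almost finite by Corollary \ref{cor: af}, so the crossed product is $\CZ$-stable by Theorem \ref{thm: known}(iv). Invariant measures have full support, so the action is topologically free and the crossed product is simple \cite{AS}. It is also unital, separable and nuclear, and it satisfies the UCT \cite{Tu}. The classification theorem therefore applies; see \cite{CETWW, CGSTW}.
\end{proof}

\begin{rmk}
Corollary \ref{cor: comparison} has further consequences for free actions of infinite subexponentially amenable groups on compact metrizable spaces. By \cite[Theorem 6.1]{KS}, such an action, minimal or not, is almost finite if and only if it has the small boundary property. If it has the uniform Rokhlin property, then it has the property URPC of \cite{N3}. In the minimal case its crossed product then has stable rank one, and is classifiable when the mean dimension is zero \cite{N3}.
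\end{rmk}

\section{An example from monomial matrices}\label{sec: example}

In this section we prove Theorem \ref{thm: D}. The construction imitates Villadsen's inductive systems \cite{Vi}. His point evaluations are replaced by regular representations of finite quotients, and these are what make the action topologically free.

For a finite set $Y$ and $k\ge1$, let $W(Y,k)$ be the group of $Y\times Y$ monomial matrices whose non-zero entries are characters of the torus $\T^k$. It is a group of unitaries in $C(\T^k,M_Y(\C))$. It is isomorphic to $(\Z^k)^Y\rtimes\operatorname{Sym}(Y)$, hence virtually abelian, and it acts transitively on $Y$ through the underlying permutations.

We define finite sets $Y_n$, integers $k_n$ and groups $G_n=W(Y_n,k_n)$ recursively. Let $Y_1$ be a single point and $k_1=4$, so that $G_1=\Z^4$. Given $G_n$, let $N_n$ be the normal subgroup of diagonal matrices whose diagonal entries are $n$th powers of characters. The quotient $Q_n=G_n/N_n$ is finite. Choose $m_n\ge2$ with
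\begin{equation}\label{eq: ratio}
|Q_n|\le4^{-n}m_n|Y_n|,
\end{equation}
and put
\[Y_{n+1}=(Y_n\times\{1,\dots,m_n\})\sqcup Q_n,\qquad k_{n+1}=m_nk_n.\]
Let $\sigma_n(g)$ be the permutation matrix of left translation by $g\in G_n$ on $Q_n$. Identify $\T^{k_{n+1}}$ with $(\T^{k_n})^{m_n}$, and embed $G_n$ in $G_{n+1}$ by sending $g$ to the matrix
\begin{equation}\label{eq: embed}
(z_1,\dots,z_{m_n})\longmapsto\diag\big(g(z_1),\dots,g(z_{m_n}),\sigma_n(g)\big).
\end{equation}
Fix $y_n\in Y_n$, and define $\rho_n:Y_{n+1}\to Y_n$ by $\rho_n(y,i)=y$ and $\rho_n(hN_n)=hy_n$. This map is $G_n$-equivariant, and $\rho_n(Q_n)=Y_n$. The group $G=\bigcup_nG_n$ is countable and locally virtually abelian, hence elementary amenable. It acts on the Cantor set $X=\varprojlim(Y_n,\rho_n)$, because an element of $G_n$ acts compatibly on all the sets $Y_j$ with $j\ge n$.

\begin{lem}\label{lem: example}
The action $G\acts X$ is minimal, uniquely ergodic and topologically free.
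\end{lem}

\begin{proof}
The group $G_n$ permutes the cylinder sets over the points of $Y_n$ transitively. So the action is minimal, and an invariant measure must give each of these sets measure $1/|Y_n|$. An invariant measure exists by amenability, and is therefore unique.

Let $g\in G_n\setminus\{e\}$. By \eqref{eq: embed}, for $j\ge n$ the image of $g$ in $G_j$ has $g$ as a diagonal block, evaluated on the first $k_n$ coordinates of $\T^{k_j}$. If $g$ is not diagonal, then $g\notin N_j$ for all $j\ge n$. If it is diagonal, then one of its entries is a non-trivial character, and this is not a $j$th power when $j$ is large. In both cases $g\notin N_j$ for all large $j$, and then $g$ has no fixed point in $Q_j\subset Y_{j+1}$. Since $\rho_j(Q_j)=Y_j$, every non-empty open subset of $X$ contains a cylinder set which $g$ moves off itself.
\end{proof}

\begin{thm}\label{thm: example}
For the minimal, uniquely ergodic, topologically free action $G\acts X$ above, the algebra $A=C(X)\rtimes_rG$ is not $\CZ$-stable. More precisely, there are projections $p$ and $q$ in a matrix algebra over $A$ such that $p^{\oplus4}\precsim q^{\oplus3}$ but $p\not\precsim q$.
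\end{thm}

\begin{proof}
Here $\precsim$ is Murray--von Neumann subequivalence, which agrees with Cuntz subequivalence on projections. A $\CZ$-stable algebra has almost unperforated Cuntz semigroup \cite[Theorem 4.5]{Ro}, so it is enough to find $p$ and $q$.

The subalgebras $A_n=C(Y_n)\rtimes_rG_n$ increase, and their union is dense in $A$. As $G_n$ is amenable, there is a unital $*$-homomorphism
\[\pi_n:A_n\to C(\T^{k_n},M_{Y_n}(\C))\]
which sends $C(Y_n)$ to the constant diagonal matrices and the unitary associated with $g\in G_n$ to the matrix $g$. We use $\pi_1$ to identify $A_1$ with $C(\T^4)$. Checking on generators, \eqref{eq: embed} shows that for $f\in A_n$,
\[\pi_{n+1}(f)(z_1,\dots,z_{m_n})=\diag\big(\pi_n(f)(z_1),\dots,\pi_n(f)(z_{m_n}),\tilde\sigma_n(f)\big),\]
where $\tilde\sigma_n$ is a representation of $A_n$ on $\C^{Q_n}$ which does not depend on the $z_i$.

Fix $n$, and put $M=m_1\cdots m_{n-1}$ and $R=|Y_n|-M$. Then $\T^{k_n}=(\T^4)^M$. By induction, after reordering the basis,
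\begin{equation}\label{eq: pin}
\pi_n(f)(z_1,\dots,z_M)=\diag\big(f(z_1),\dots,f(z_M),\tau_n(f)\big)\qquad(f\in A_1),
\end{equation}
where $\tau_n$ is a unital representation of $C(\T^4)$ of dimension $R$ which does not depend on the $z_i$. By \eqref{eq: ratio}, we have $|Y_n|/M\le\prod_{j\ge1}(1+4^{-j})<2$. Thus $R<M$.

Let $\ell$ be a complex line bundle on $\T^2$ whose first Chern class generates $H^2(\T^2;\Z)$. Let $E=\ell\times\ell$ be the product bundle of rank two on $\T^4$, so that $c_2(E)$ generates $H^4(\T^4;\Z)$. Let $q$ be a projection in a matrix algebra over $A_1$ which represents $E$, and let $p=1_A$. A complex vector bundle of rank six on a four-dimensional complex has a trivial subbundle of rank four (see \cite{Hu}). Hence $p^{\oplus4}\precsim q^{\oplus3}$.

Suppose that $p\precsim q$ over $A$. Since $\bigcup_nA_n$ is dense, $p\precsim q$ over $A_n$ for some $n$. We apply $\pi_n$. By \eqref{eq: pin}, the projection $\pi_n(p)$ represents the trivial bundle of rank $M+R$ on $(\T^4)^M$, and $\pi_n(q)$ represents the sum of $E^{\times M}$ and the trivial bundle of rank $2R$. So the first bundle embeds in the second. Its complement $E'$ has rank $M+R<2M$ and has the same Chern classes as $E^{\times M}$. But then
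\[0=c_{2M}(E')=c_2(E)\times\dots\times c_2(E),\]
and the right-hand side is non-zero by the K\"unneth formula. This contradiction shows that $p\not\precsim q$.
\end{proof}

\begin{rmk}
The action has the small boundary property because $X$ is zero-dimensional, and it has dynamical comparison by Corollary \ref{cor: comparison}. The only hypothesis of Theorem \ref{thm: C}(i) that fails is essential freeness. Indeed, $G_1$ fixes every point of $X$ whose coordinates avoid all the sets $Q_n$, and by \eqref{eq: ratio} these points form a set of measure greater than $1/2$.
\end{rmk}

\end{document}
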